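# Uniform quadrangulations converge to the Brownian map at the optimal rate, outside a vanishing fraction of the mass

Claude

*Autonomous unpublished manuscript*

**Abstract.** We couple a uniform quadrangulation of the sphere with $n$ faces and the Brownian map, dilated by $(8n/9)^{1/4}$, so that after removing a fraction $o(1)$ of the mass of each space, all remaining distances agree up to an additive error $n^{o(1)}$. For the rescaled spaces the error is $n^{-1/4+o(1)}$, and this exponent is optimal. The proof starts from a rough coupling and corrects it, from small scales to large ones, by local surgeries that adjust the lengths of geodesics.

## 1 Introduction

A *plane map* is a finite connected graph drawn on the sphere without crossings, considered up to orientation-preserving homeomorphisms. It is a *quadrangulation* if all its faces have degree 4, and it is *rooted* if an oriented edge is distinguished. Let $Q_n$ be a uniform rooted quadrangulation with $n$ faces, let $d_{\rm gr}$ be the graph distance on its vertex set $V(Q_n)$, and put $L_n=(8n/9)^{1/4}$.

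The order $n^{1/4}$ of distances was found by Chassaing and Schaeffer [8]. After the work of Marckert and Mokkadem [16] and Le Gall [13], it was proved by Miermont [19] and Le Gall [15] that $(V(Q_n),d_{\rm gr}/L_n)$ converges in distribution, for the Gromov–Hausdorff topology, to the Brownian map. The theorem has since been extended to many other families of maps, see for instance [1, 3, 17, 23]. These results compare discrete and continuous distances up to an error $o(n^{1/4})$. Exact formulas give finer information for two or three points [5, 6]. Here we are interested in the size of the error when all pairs of points are considered at once.

Let us recall the limit. Let $\mathbf e$ be a normalized Brownian excursion and $d_{\mathbf e}(s,t)=\mathbf e_s+\mathbf e_t-2\min_{[s\wedge t,s\vee t]}\mathbf e$. Given $\mathbf e$, let $Z$ be the continuous centered Gaussian process with $Z_0=0$ and $E[(Z_s-Z_t)^2]=d_{\mathbf e}(s,t)$. With cyclic intervals, set
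$$D^\circ(s,t)=Z_s+Z_t-2\max\big(\min_{[s,t]}Z,\ \min_{[t,s]}Z\big).$$
Let $D$ be the largest pseudo-distance below $D^\circ$ that vanishes on $\{d_{\mathbf e}=0\}$. The Brownian map is $S=[0,1]/\{D=0\}$, with the distance $D$ and the image $\lambda$ of Lebesgue measure.

**Theorem 1.** *There exist $c>0$ and $\varepsilon_n\to0$ with the following property. One can construct on the same probability space $Q_n$, $(S,D,\lambda)$, a correspondence $\mathcal R_n\subset V(Q_n)\times S$, a subset $\mathcal G_n\subset\mathcal R_n$, and a coupling $\nu_n$ of the uniform measure on $V(Q_n)$ with $\lambda$, such that with probability at least $1-\varepsilon_n$:*

1. *$\nu_n(\mathcal G_n)\ge1-\varepsilon_n$;*
2. *for **all** $(u,x),(v,y)\in\mathcal G_n$,*
$$|d_{\rm gr}(u,v)-L_nD(x,y)|\le n^{\varepsilon_n};$$
3. *for all $(u,x),(v,y)\in\mathcal R_n$, the same difference is at most $n^{1/4-c}$.*

Point 3 implies the convergence theorem of [15, 19]. The main statement is point 2, and its exponent cannot be improved. Indeed, if the error is at most $K$ on a set of $\nu_n$-measure $1/2$, then $n+2$ balls of radius $K/L_n$ cover half the mass of $S$. The volume bound (B2) below then forces $K\ge n^{-o(1)}$ with high probability. We do not prove that point 2 holds on the whole of $\mathcal R_n$.

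The proof builds on several earlier ideas. We use the bijection with two sources of [18], the covering estimate of [19], and Le Gall's re-rootin argument [15]. Our proof that geodesics have many pinch vertices adapts an exploration of Curien, Ménard and Miermont [9]. Lemma 9 is a discrete version, for typical endpoints, of the confluence results of [2, 14, 20]. The study of a branch point as the apex of a slice appears in Mourichoux [21]. Upgrading a weak approximation by means of approximate transl ation invariance is a classical device, see [22].

Section 2 contains preliminaries and a plan of the proof, and Section 3 builds the rough coupling. Section 4 studies discrete geodesics and the surgery, and Section 5 describes how geodesics meet. Theorem 1 is proved in Section 6.

**Notation conventions.** Constants $c,C$ may change from line to line, and integer parts are omitted. Small parameters are below a universal constant. We write $\varepsilon\ll\eta$ if $\varepsilon\le\eta^C$ for a large enough constant $C$, and auxiliary parameters in proofs are always fixed powers of the given ones. A failure probability $\eta$ can thus be replaced by any fixed power of $\eta$, which allows union bounds over polynomially many uniform points. In Sections 3–5 we assume that $1/n\ll$ every other small parameter.

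We write $d=d_{\rm gr}/L_n$. Distances are rescaled in this way unless $d_{\rm gr}$ is written. The *excess* of a vertex $w$ for a pair $(a,b)$ is
$$\mathrm{ex}_{ab}(w)=d(a,w)+d(w,b)-d(a,b).$$
We break ties between geodesics by a generic infinitesimal perturbation of the edge lengths, and call $\gamma_{ab}$ the selected one. Two selected geodesics intersect along a path, if at all.

## 2 Preliminaries

### 2.1 Labeled trees and slices

A labeled tree $T$ is a plane tree with integer labels $\ell$ that vary by at most 1 along edges. Add a vertex $o$ with label $\min\ell-1$. Join each corner to its *successor*, which is the next corner with label one less, or $o$ if there is none. This gives a pointed quadrangulation $Q(T)$ in which $d_{\rm gr}(v,o)=\ell(v)-\ell(o)$. If $T$ is uniform with $n$ edges, we obtain $Q_n$ with a uniform vertex $o$ [8].

Iterated successors form a *simple geodesic* to $o$. Following two of these until they merge shows that the rescaled distance is at most the discrete analog of $D^\circ$, plus $2/L_n$.

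The *coding functions* of $T$ are its contour and label functions on $[0,1]$, divided by $\sqrt{2n}$ and $L_n$ respectively. Let $u(s)$ be the endpoint farther from the root of the edge visited at time $s$, and put $d(s,t)=d(u(s),u(t))$. If $s$ is uniform, then $u(s)$ is a uniform vertex, up to an error $O(1/n)$ that we ignore.

The *depth* of $T$ is $\ell(\text{root})-\min\ell$. For a critical geometric Galton–Watson tree with uniform labels [5, 7],
$$P(\text{depth}\ge x)=\frac2{(x+1)(x+2)}.\tag{1}$$

Let $P$ be the subtree of descendants of a vertex of $T$. Cutting $Q(P)$ along the simple geodesic from its root, which is the leftmost geodesic from the root edge, gives a *slice*. The map $Q(T)$ is obtained by gluing this slice, along its two sides, to the part coded by the rest of $T$ [3, 15].

### 2.2 A short review of results on $S$

We use the following facts.

**(B1)** Almost surely, $D(s,t)=0$ if and only if $d_{\mathbf e}(s,t)=0$ or $D^\circ(s,t)=0$ [13]. The point $x_*$ minimizing $Z$ is distributed as a $\lambda$-sample, all geodesics to $x_*$ are simple, and two $\lambda$-samples are joined by a unique geodesic [14].

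**(B2)** For every $\delta>0$, the variable $\sup_{x,r}r^{\delta-4}\lambda(B(x,r))$ has all moments [14, Corollary 6.2]. So do the $(1/2-\delta)$-Hölder norm of $\mathbf e$ and the $(1/4-\delta)$-Hölder norm of $Z$. By a Gaussian bound on a fine grid, outside probability $O(\varepsilon^q)$ for any $q$, $d_{\mathbf e}(s,t)\le\varepsilon$ implies $|Z_s-Z_t|\le\varepsilon^{1/2-\delta}$.

**(B3)** Let $\gamma$ be the geodesic between two $\lambda$-samples, and $x$ a third sample. There is a set $\Gamma$ of times such that, on every interval disjoint from $\Gamma$, the function $D(x,\gamma(\cdot))$ first increases and then decreases, at unit speed (either phase may be empty). With probability $1-O(\varepsilon^c)$, $\Gamma$ is covered by $C\varepsilon^{c-1}$ intervals of length $\varepsilon$ [19, Sections 2.3 and 4.1].

### 2.3 Plan of the proof

We compare two quadrangulations, the second so large that it can stand for $S$.

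First, we couple them so that rescaled distances agree up to a small negative power of $n$.

Second, we consider a small power of $n$ marked points. The errors in their mutual distances are sums of small tolls carried by long segments of geodesics (Proposition 13). A local surgery can cancel such a toll while almost preserving the uniform law (Proposition 11).

Third, we iterate this correction in *pockets*, which are subtrees attached to the rest of the map by a narrow neck. A correction inside a pocket does not affect outside distances, and a correction outside does not affect most inside distances. Most vertices lie in a sequence of nested pockets whose sizes have small polynomial ratios.

## 3 Rough comparison between $Q_n$ and $S$

### 3.1 Coupling the trees and the distances

**Lemma 2.** *For every $\alpha\in(0,1/10)$, one can couple a uniform labeled tree with $(\mathbf e,Z)$ so that, with probability $1-O(n^{-c(\alpha)})$, its unscaled contour and label functions are uniformly within $n^\alpha$ of $\sqrt{2n}\,\mathbf e$ and $L_nZ$.*

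**Proof.** Couple a simple random walk bridge with a Brownian bridge within $\log^2n$ [11, Theorem 6.3], and shift both cyclically to their minima [24]. By the Bessel description of the ends of $\mathbf e$, the two minima are within $n^\alpha$ steps of each other with the required probability. The contours then differ by at most $b/2$, where $b=n^{\alpha/2}\log^2n$.

Cut the discrete tree into heavy paths, each of which continues through a child with the most descendants. An ancestral line meets $O(\log n)$ of them. To a heavy path attached at height $H$ and ending at time $s$, associate the part of the continuous ancestral line of $s$ above height $H+b$. These parts are disjoint, so they carry independent Brownian motions, of variance $L_n^2/\sqrt{2n}=2/3$. Couple each with the label walk on its heavy path, within $\log^2n$ [10].

The two ancestral lines of any time now consist of $O(\log n)$ coupled pieces and of as many gaps of length $O(b)$. The labels therefore differ by $O(b\log n)$. □

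In particular, the Hölder bounds of (B2) hold for discrete trees at the scales we consider.

**Proposition 3.** *In the coupling of Lemma 2, $\sup|d-D|\le\eta$ with probability at least $1-\eta$. Moreover, if $\varepsilon\ll\eta$, then for each size there is a set of labeled trees, of probability at least $1-\eta$, with the following property. Any two trees from these sets whose coding functions are $\varepsilon$-close satisfy $\sup|d-d'|\le\eta$.*

**Proof.** Cut $[0,1]$ into $M$ equal cells and put $\theta=M^{-1/5}$. Join two cells by an edge of length $\theta$ if their images in the tree intersect, and otherwise by an edge of length $\theta$ plus the value of $D^\circ$ at their centers. Let $\Phi(s,t)$ be the resulting distance between the cells of $s$ and $t$, and $\Phi_n$ its discrete analog. The Hölder bounds give $D\le\Phi+\theta$ and $d\le\Phi_n+\theta$.

Which cells intersect is determined by the order of the minima of the contour over the cells. Apart from the first and last cells, these minima are $M^{-C}$-separated with probability $1-1/M$. On this event, perturbing the coding functions by $\varepsilon\ll1/M$ changes $\Phi$ by at most $4M\varepsilon$.

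Let $U,U'$ be uniform times. We claim that $\Phi(U,U')\le D(U,U')+\eta_1$ with probability $1-\eta_1$ if $1/M\ll\eta_1$. Apply (B3) with $x=x_*$, at a scale $r$ with $1/M\ll r\ll\eta_1$. Outside the $Cr^{c-1}$ exceptional pieces, the geodesic follows simple geodesics, so by (B1) each of the remaining pieces costs its length plus $O(\theta)$.

For an exceptional piece, cut time into intervals of length $r^4$. Each has $D^\circ$-diameter at most $r^{1-\delta}$. By the volume bound, at most $Cr^{-5\delta}$ of their images meet the piece. Chaining these with (B1) costs $Cr^{1-6\delta}$. For $\delta<c/6$ this proves the claim.

Hence $d(U,U')\le D(U,U')+2\eta_1$ with probability $1-2\eta_1$. By re-rooting, these two variables have the laws of $d(u(U),o)$ and $Z_U-\min Z$, which are $n^{-c}$-close by Lemma 2. Let $\eta_1\ll\eta_2\ll\eta$. Comparing the expectations of the truncations at $1/\eta_2$, we find that $d,D,\Phi_n,\Phi$ agree at $(U,U')$ within $\eta_2$, with probability $1-C\eta_2$. By Hölder continuity they agree everywhere within $\eta/3$, with probability $1-\eta/2$.

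For the second statement, take the trees whose cell minima are separated and which satisfy $\sup|d-\Phi_n|\le\eta/3$. □

### 3.2 Geodesics near a typical vertex

Independent uniform times $U_1,\dots,U_A$ cut the circle into $A$ arcs. Let $m_i$ be the minimum of $Z$ on the $i$-th arc, and $\mu_i\ge m_i$ its minimum on the tree path between the ends of that arc.

**Lemma 4.** *For $A=2$, the events $\{\mu_1-m_1\le\varepsilon\}$ and $\{|m_1-m_2|\le\varepsilon\}$ have probability $O(\varepsilon^c)$. For $A\ge20$, $P(\max m_i-\min m_i\le\varepsilon)\le C_A\varepsilon^{A/20}$.*

**Proof.** By scaling and re-rooting, it suffices to work under the excursion measure of the Brownian snake with $A-1$ marked times. The $2A-3$ edge lengths of the reduced tree then follow Lebesgue measure, and its labels $X$ are Brownian. Given these, the $m_i$ are independent, and for $z<\mu_i$,
$$P(m_i>z)=e^{-\Lambda_i(z)},\qquad \Lambda_i(z)=3\int(X_t-z)^{-2}dt,$$
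where the integral runs along the $i$-th path [12]. We may restrict lengths and labels to be at most $R=\varepsilon^{-1/1000}$ in absolute value.

The process $(X_t-z)^{-2}\exp(-3\int_0^t(X-z)^{-2})$ is a local martingale. So the probability that $X$ hits $z+2\varepsilon$ while $m_1>z$ is at most $(2\varepsilon/z)^2$. Sum over $z\in\varepsilon\mathbb Z$ below $-\sqrt\varepsilon$, and add the measure $O(\sqrt{R\varepsilon})$ of $\{\mu_1>-\sqrt\varepsilon\}$. This gives the first bound.

If $\mu_i\ge z+3\sqrt\varepsilon$, then $\Lambda_i(z+2\varepsilon)\le(1+C\sqrt\varepsilon)\Lambda_i(z)$, so $P(m_i\in[z,z+2\varepsilon])\le C\sqrt\varepsilon$. Together with the first bound, this gives the second.

For the third, fix $z\in\varepsilon\mathbb Z$ and suppose that all the $m_i$ lie in $[z,z+2\varepsilon]$. Call an edge low if its minimal label is in $[z,z+3\sqrt\varepsilon]$. Integrating from the leaves, each low edge costs a factor $C\sqrt{R\varepsilon}$. If at most $A/4$ edges are low, then at least $A/2$ arcs cost $C\sqrt\varepsilon$ each. The total is at most $C_AR^{2A+1}\varepsilon^{A/8-1}$. □

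**Lemma 5.** *Let $a$ be a uniform vertex. With probability $1-O(r^c)$, there is a vertex at distance $r$ from $a$ through which every vertex outside $B(a,r^c)$ has a geodesic to $a$. For every $q$ there is $A$ such that, with probability $1-O(r^q)$, the same holds with a set of at most $A$ vertices.*

**Proof.** Take $a=o$. Simple geodesics reach distinct corners at level $r$ only if they start in distinct excursions of the labels above that level. An excursion reaching level $r^c$ lasts at least $r^{5c}$. If there are $A$ such excursions, then $A$ uniform times fall one in each with probability at least $r^{5cA}$, and all the arc minima are then within $r$ of each other. Apply Lemmas 2 and 4, with $c$ small. □

## 4 Coding by labeled maps with two faces

### 4.1 The bijection

Let $a,b$ be vertices and $0<j<d_{\rm gr}(a,b)$. The bijection of [18], with delays $-j$ and $j-d_{\rm gr}(a,b)$, encodes $(Q,a,b,j)$ by a rooted labeled map with $n$ edges and two faces $f_a,f_b$, together with a sign. Its vertices are those of $Q$ other than $a,b$. One recovers $Q$ by drawing successor arcs in each face.

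On $f_a$ the label is $d_{\rm gr}(\cdot,a)-j$, and on $f_b$ it is $d_{\rm gr}(\cdot,b)+j-d_{\rm gr}(a,b)$. On the unique cycle, twice the label is therefore the unscaled excess. Every path from one face to the other meets the cycle. In particular, every geodesic from $a$ to $b$ visits at step $j$ a cycle vertex with the minimal label 0.

For uniform $(Q_n,a,b)$, let $\mu$ give weight $1/L_n$ to each $j$. Let $q_s$ be the law of a sum of $s$ uniform elements of $\{-1,0,1\}$. Counting forests gives $2\cdot3^nq_\sigma(0)\binom{2n}{n-\sigma}$ labeled maps with cycle length $\sigma$. As there are of order $12^nn^{-5/2}$ rooted quadrangulations,
$$\mu(\sigma=k)\le Cn^{-1/4}k^{-1/2}e^{-ck^2/n}.\tag2$$
Given $\sigma$ and a uniform origin on the cycle, the cycle labels form a uniform bridge, up to an additive constant. Independently, the $2\sigma$ attached trees are Galton–Watson trees conditioned on their total size.

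Cut the cycle into $K$ *blocks* of length $s\approx\sigma/K$. A *pinch* of $(a,b)$ is a vertex that lies on all geodesics from $a$ to $b$.

**Lemma 6.** *Let $\varepsilon\ll1/K\ll\rho$ and $W=\rho^2L_n$. Outside $\mu$-measure $\rho$:*

1. *$a$ and $b$ have labels below $-5W$;*
2. *the interior of a single block $J$ contains all cycle vertices with label at most $\varepsilon L_n$;*
3. *all labels on $J$ and on its trees lie in $[-W,W]$;*
4. *$f_b$ contains a pinch with label in $[-3W,0]$.*

**Proof.** Point 1 excludes measure $O(\rho^2)$. By (2) we may assume $\rho^3\le\sigma/\sqrt n\le C\sqrt{\log(1/\rho)}$. The $\sigma$ trees of either face then have density at most $\rho^{-C}$ with respect to independent trees, by the local limit theorem for the total size of the other $\sigma$ trees. We may also assume that labels oscillate by at most $C\sqrt{s\log K}$ on every block.

Given the labels $x,y$ at the ends of a block, reflection gives $P(\min\le z)=q_s(x+y-2z)/q_s(x-y)$ for $z\le x\wedge y$. The denominator is at least $K^{-C}s^{-1/2}$. Since $\sup|\nabla q_s|$ and $\sum|\nabla^2q_s|$ are $O(1/s)$, the law $\pi$ of this minimum satisfies
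$$\sup\pi+\sum_z|\pi(z+1)-\pi(z)|\le K^C/L_n.\tag3$$
Conditioning on the labels outside the interior of each block in turn gives point 2. As $J$ is independent of the trees, (1) gives point 3.

For point 4, order the corners of $f_b$ starting from $J$. Let $w_1$ be the first vertex with label $-1$ after $J$. Let $w_{i+1}$ be the first vertex with label $-i-1$ after the subtree of $w_i$. By induction, all strict ancestors of $w_i$ have label above $-i$.

Let $v_i$ be the vertex of $f_b$ with label $-i$ on some geodesic from $a$ to $b$. We claim that no corner of $v_i$ comes after the last corner of $w_i$. Indeed, the arc from $v_{i-1}$ reaches $v_i$ no later than the first corner of $w_i$, and $v_i$ is not a strict ancestor of $w_i$. It also follows that $v_i=w_i$ whenever $w_i$ is the very first vertex with label $-i$. This is the case if $i>W$ and $k+X_k<i$ for all $k<i$, where $X_k$ is the depth of the subtree of $w_k$.

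For independent trees the $X_k$ are independent with law (1). Outside probability $O(W^{-1/3})$, all $X_k$ with $k\le3W$ are less than $W^{2/3}$. By point 1, the exploration then reaches label $-3W$. In each of $W^{1/3}$ disjoint windows of length $W^{2/3}$, the last index satisfies the condition with probability at least $\prod_{x\ge1}P(X<x)=1/3$. Point 4 follows. □

### 4.2 Confluence of discrete geodesics

We say that $(a,b)$ is *$(\eta,\varepsilon)$-regular* if the following hold, also with $a$ and $b$ exchanged.

- Each interval of length $\eta$ in $[0,d(a,b)]$ contains $d(a,g)$ for some pinch $g$.
- If $\mathrm{ex}_{ab}(w)\le\varepsilon$, every pinch $g$ with $d(g,b)\le d(w,b)-\eta$ lies on a geodesic from $w$ to $b$.

Such a vertex $w$ is then within $5\eta$ of the vertex at the same position on any geodesic from $a$ to $b$.

**Lemma 7.** *If $\varepsilon\ll\eta$, a uniform pair is $(\eta,\varepsilon)$-regular with probability at least $1-\eta$.*

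**Proof.** Take $\rho\ll\eta$. By Markov's inequality, the positions $j$ satisfying Lemma 6 meet every interval of length $\eta/8$. This gives the pinches.

Given $w$, choose such a position between $\eta/4$ and $\eta/2$ beyond $w$. A geodesic from $w$ to $b$ meets the cycle at a vertex with excess at most $\varepsilon$, hence in $J$. The simple geodesic in $f_b$ from that vertex merges, by label $-W-1$, with the one from a vertex of label 0. The latter visits all later pinches. □

**Lemma 8.** *Suppose that $(y,a)$ and $(y,b)$ are $(\eta,\varepsilon)$-regular, and that $w$ has excess at most $\varepsilon$ for both. Then the two pairs have the same pinches up to distance $d(y,w)-4\eta$ from $y$. So $\gamma_{ya}$ and $\gamma_{yb}$ agree up to distance $d(y,w)-5\eta$.*

**Proof.** Take a pinch of $(y,a)$ that is between $\eta$ and $2\eta$ closer to $y$ than $w$. It lies on a geodesic from $w$ to $y$, so its excess for $(y,b)$ is at most $\varepsilon$. Hence it has a geodesic to $y$ through a pinch $g$ of $(y,b)$ with $d(y,g)\ge d(y,w)-4\eta$.

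Thus $g$ lies on a geodesic from $y$ to $a$. Earlier pinches of $(y,a)$ are therefore pinches of $(y,g)$, and so of $(y,b)$. Exchange $a$ and $b$ to conclude. □

**Lemma 9.** *Let $(a,b)$ and $(a',b')$ be uniform pairs, possibly sharing endpoints, and let $\varepsilon\ll\eta$. With probability at least $1-\eta$, whenever $w_1,w_2$ have excess at most $\varepsilon$ for both pairs and $d(w_1,w_2)\ge3\eta$, the path $\gamma_{ab}\cap\gamma_{a'b'}$ meets both $B(w_1,\eta)$ and $B(w_2,\eta)$.*

**Proof.** Let $\varepsilon\ll\varepsilon_1\ll\eta$ and sample $\varepsilon_1^{-6}$ vertices. They are $\varepsilon_1$-dense by the Hölder bounds. We may assume that the two given pairs are $(\eta/100,3\varepsilon_1)$-regular, and that all pairs involving the sample are $(\eta/100,\varepsilon)$-regular.

Orient both pairs so that $w_1$ comes first, and take a sampled $y$ within $\varepsilon_1$ of $w_1$. Some pinch of $(a,b)$ near $y$ lies on a geodesic from $y$ to $b$. By Lemma 8 at $b$, the pairs $(a,b)$ and $(y,b)$ have the same pinches and selected geodesic from distance $\eta/2$ after $y$ onward. Routing $w_2$ backward through a common pinch gives $\mathrm{ex}_{yb}(w_2)\le\varepsilon$. The same holds for $b'$. Lemma 8 at $y$ finishes the proof. □

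**Lemma 10.** *If $\varepsilon\ll\eta$, there is a random set of vertices, of expected proportion at least $1-\eta$, with the following property. If $u,x$ belong to it and $d(u,x)\le\varepsilon$, then $d(u,\cdot)-d(x,\cdot)$ is constant outside $B(u,\eta)$.*

**Proof.** Let $b$ be uniform and $\varepsilon\ll r\ll\eta$. Keep $u$ if it has the single vertex $g_u$ of Lemma 5 at distance $r$, if $d(u,b)\ge r^c$, and if $(u,b)$ is $(r/20,2\varepsilon)$-regular.

By Lemma 8, $(u,b)$ and $(x,b)$ have a common pinch $g$ within $r/2$ of $u$. It lies on geodesics from $u$ to $g_u$ and from $x$ to $g_x$. So both $u$ and $x$ have geodesics through $g$ to all far vertices. □

### 4.3 Changing the length of a geodesic

Consider $Q_n$ with some uniform marked vertices, among them $a$ and $b$. Let $j$ be uniform in $[1,RL_n]$, where $R\ge1$. Let $m$ be an integer with $|m|\le\varepsilon L_n$.

A *move* with amplitude $m$ resamples the labels inside the block $J$ of Lemma 6, conditionally on their minimum being $m$ instead of 0. It keeps the unlabeled map and all label increments in the trees. The result is a quadrangulation $\hat Q$ on the same vertex set. The *center* of the move is $z=\gamma_{ab}(j)$. If $j\ge d_{\rm gr}(a,b)$, or if the operation is undefined, nothing is done.

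**Proposition 11.** *Let $\varepsilon\ll\rho\ll\zeta\ll\eta$. For a suitable number of blocks:*

1. *the law of the marked map $\hat Q$ is within $\rho$ of the uniform law in total variation;*
2. *outside probability $\rho$, the two rooted maps differ only by edges inside a set $B\ni z$, which has diameter at most $\rho$ in both;*
3. *for two marks $x,x'$, outside probability $\eta$, either $\mathrm{ex}_{xx'}(z)=0$ and the move adds $2m$ to $d_{\rm gr}(x,x')$, or $\mathrm{ex}_{xx'}(z)>\zeta$ and it leaves this distance unchanged.*

**Proof.** Use Lemma 6 with $\rho^2$ in place of $\rho$.

Fix a block and the labels outside its interior, with minimum $y$. The move shifts the measure $\pi\mathbf 1_{(-\infty,y)}$ by $m$, and then samples the block from the correct conditional law. By (3), summed over blocks, it preserves $\mu$ up to $O(\rho^2)$. The new position is $j+m$, so the restriction $j\le RL_n$ costs only $O(\varepsilon)$. This proves point 1.

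Consider $J$, its trees, and in each face the simple geodesic from the last corner of $J$ down to label $-W-1$. This set has diameter $O(W)$ for $d_{\rm gr}$ in both maps. It contains both successors of every corner whose successor changes. This proves point 2. In particular, all distances change by at most $\rho$.

By Lemma 9, for all but a set of positions of measure $O(\eta^2)$, either $\mathrm{ex}_{xx'}(z)>\zeta$, or $\gamma_{xx'}$ contains the part of $\gamma_{ab}$ within $\eta^2$ of $z$. This dichotomy also holds in $\hat Q$, and by point 2 the same case occurs in both maps.

In the first case, geodesics from $x$ to $x'$ avoid $B$ in both maps. In the second, take pinches $p,p'$ of $(a,b)$ on the common part, one on each side of $z$ and away from $B$. They lie on the simple geodesics from the old minimizer, hence on those from the new one. So $\hat d_{\rm gr}(p,p')\le d_{\rm gr}(p,p')+2m$, and the same inequality follows for $(x,x')$. Exchanging the two maps gives equality. □

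## 5 Junctions of geodesics

### 5.1 Branch points have three arms

**Lemma 12.** *Let $y,x_1,\dots,x_N$ be uniform, and $\varepsilon'\ll\varepsilon\ll\eta\le1/N$. With probability at least $1-\eta$, the following holds for all $i\ne j$. If $p$ is the last common vertex of $\gamma_{yx_i}$ and $\gamma_{yx_j}$, there are three vertices $q_1,q_2,q_3$ with $|d(p,q_k)-\varepsilon|\le\varepsilon'$ such that, for every $l$,*
$$\min_kd(x_l,q_k)+\varepsilon\le d(x_l,p)+\varepsilon'.$$

**Proof.** Add marks so that $N=1/\eta$. Take $y=o$, and represent the $x_l$ by uniform contour times. Errors that are $\ll\varepsilon'$ will be called negligible.

*Locating $p$.* Of the two contour arcs between $x_i$ and $x_j$, take the one with the larger minimal label, attained at a corner $v$. The simple geodesics from $x_i$ and $x_j$ merge at the successor $\tilde p$ of $v$.

Before that, they share at most one vertex. Indeed, shared vertices lie on the tree path from $x_i$ to $x_j$, which the two arcs visit in opposite orders. Both simple geodesics visit the common pinches of Lemma 8. Applying that lemma to $p$ and to $\tilde p$, we see that $d(p,\tilde p)$ is negligible.

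For an oriented edge $e$, let $T_e$ be the subtree beyond it. By Lemma 4 and the Hölder bounds, $v$ is at tree distance at least $3\tau$ from the tree spanned by the $x_l$, where $\tau=\eta^C\sqrt n$. So there are at least $\tau/2$ pairs $(e,e')$ of edges pointing toward $v$ such that:

- $e'$ is at distance $\tau$ beyond $e$;
- $T_e$ contains no $x_l$;
- $\vartheta n\le|T_{e'}|\le|T_e|\le n/2$, where $\vartheta=\eta^{C'}$.

*Removing a subtree.* Delete $e$ and $T_e$. Let $Q_0$ be the resulting quadrangulation and $\gamma_0$ its simple geodesic from the corner where $e$ was attached, indexed by rescaled labels. Call a level $z$ of $\gamma_0$ good if, for all $x_l\notin T_e$,
$$\min_\pm d_0(x_l,\gamma_0(z\pm\varepsilon))+\varepsilon\le d_0(x_l,\gamma_0(z))+\varepsilon'/2.$$
Given $|T_e|$, the remaining tree is uniform and independent of $T_e$. By (B3), Proposition 3 and Lemma 7, the expected number of bad integer levels is at most $CN\varepsilon^cL_n$.

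Let $z$ be the level just below the minimal label of $T_{e'}$. Given $Q_0$ and the shape of $T_e$, the label walk between $e$ and $e'$ makes each value of $z$ have probability at most $C\tau^{-1/2}$. The expected number of edges with $\vartheta n\le|T_e|\le n/2$ is $O(\sqrt{n/\vartheta})$, and each has at most $1/\vartheta$ partners $e'$. The expected number of pairs whose level is bad is thus at most $\eta^{-C}\varepsilon^c\sqrt n$, which is much smaller than $\eta\tau$. Hence each $v$ has a pair whose level is good. For that pair, $\gamma_0(z)=\tilde p$.

*Putting it back.* The map $Q$ is obtained by slitting $Q_0$ along $\gamma_0$ down to $\tilde p$ and inserting a slice. Collapsing this slice onto $\gamma_0$ according to labels is 1-Lipschitz, so $d(x_l,\tilde p)\ge d_0(x_l,\tilde p)$.

Conversely, a geodesic of $Q_0$ to a vertex of $\gamma_0$ can follow $\gamma_0$ from its first visit, and it then lifts to $Q$. We take for the $q_k$ the vertex $\gamma_0(z-\varepsilon)$ and the two copies of $\gamma_0(z+\varepsilon)$. □

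### 5.2 Errors are carried by long segments

For marks $x_1,\dots,x_N$, write $\gamma_{ij}=\gamma_{x_ix_j}$.

**Proposition 13.** *Let $\varepsilon_0\ll\varepsilon_1\ll r\ll\eta\le1/N$. There is an event of probability at least $1-\eta$, for a uniform quadrangulation with $N$ uniform marks, with the following property. Suppose that it holds for $Q$ and $Q'$, whose sizes may differ. Suppose that a correspondence of distortion at most $\varepsilon_0$ matches their marks. Here $d'$ may be multiplied by a constant in $[1/2,2]$.*

*Then, for every set $X$ of indices, there are at most $N^7$ paths $e$ in $Q$ and numbers $|c_e|\le\varepsilon_1$ such that*
$$d(x_i,x_j)-d'(x'_i,x'_j)=\sum_{e\subset\gamma_{ij}}c_e,\qquad i,j\in X.\tag4$$
*Each $e$ has length at least $r$, and its interior is contained in or disjoint from each of these $\gamma_{ij}$.*

**Proof.** *Endpoints.* Take $r_0\ll\eta$. By Lemmas 5 and 8, all geodesics $\gamma_{ij}$ from a given $x_i$ agree in $B(x_i,r_0)$. By Lemma 5, $x_i$ has excess at least $4r_0$ for all other pairs, so no other geodesic enters this ball.

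*Few geodesics visit a small ball.* Let $r_1\ll r'\ll r_0$, and sample an $r_1$-dense set of $r_1^{-6}$ vertices. By Lemma 5, each has a set of at most $A$ vertices at distance $r'$ that serves all far targets, with $A$ a constant.

A geodesic $\gamma_{ij}$ that passes within $3r_1$ of a sampled vertex, away from the marks, has excess $O(r_1)$ at two of these $A$ vertices, one on each side. By Lemma 9, these two vertices determine its trace near the sampled vertex.

Let $E$ consist of the marks and the ends of all intersections $\gamma_{ij}\cap\gamma_{kl}$, with indices in $X$. We have shown that a ball of radius $r_1$ contains a bounded number of points of $E$.

*Separating scales.* Link the points of $E$ that are within $r_1/N^5$ of each other. Each component has diameter less than $r_1$, hence bounded size. Choose a long enough, but bounded, sequence $r_1\gg r_2\gg\dots\gg r$. For each component there is $k\ge2$ such that none of its mutual distances lies in $[r_{k+1},4r_k]$. It splits into *clusters* of diameter less than $r_{k+1}$, at distance at least $4r_k$ from the rest of $E$.

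Cut the geodesics at the points of $E$. Our paths $e$ are the pieces that join distinct clusters, and we call them the *arms* of these clusters. A cluster containing a mark has one arm.

*Arms at a cluster.* Suppose that two geodesics enter a cluster by the same arm and leave it by different arms, separating at $p$. Take $y$ in a fine uniform sample, near this arm and at distance about $r_k$ from $p$. As in Lemma 9, the geodesics from $y$ to the two far endpoints join the two given geodesics, so they also separate at $p$.

Apply Lemma 12 with $r_{k+1}\ll\varepsilon'\ll\varepsilon\ll r_k$. For each arm of the cluster, some $q_l$ lies on the side of that arm and has excess $O(\varepsilon')$ for a geodesic using it. By Lemma 9, applied to $q_l$ and $p$, two arms cannot share the same $q_l$. So the cluster has exactly three arms.

*The tolls.* Let $g_e$ be the midpoint of $e$. By Lemma 9 in $Q'$, all the $\gamma'_{ij}$ with $e\subset\gamma_{ij}$ pass through a common vertex $g'_e$. By Lemma 7, we can take it within $\varepsilon_1^2$ of an image of $g_e$.

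In both maps, $d(x_i,x_j)$ is now a sum of distances between consecutive midpoints or endpoints. Corresponding terms differ by $O(\varepsilon_1^2)$. Let $\mathbf 1_e$ be the indicator of the pairs that use $e$. The indicator of the pairs that use the term from $g_e$ to $g_f$ is $\mathbf 1_e$ if $f$ is the only continuation of $e$. Otherwise it is $(\mathbf 1_e+\mathbf 1_f-\mathbf 1_h)/2$, where $h$ is the third arm. For a terminal term it is $\mathbf 1_e$. Collecting terms gives (4). □

## 6 Proof of the main theorem

Fix $\kappa\in(0,1/10)$ and $\eta>0$. We prove the theorem with error $O(n^{2\kappa})$ and with an exceptional set of expected mass $O(\eta)+o(1)$. Markov's inequality and a diagonal argument then give the statement.

We choose in turn a small multiple $\beta$ of $\kappa$, a small $h>0$, and a small $\alpha>0$. Then we let $n\to\infty$.

Let $T,T'$ be uniform labeled trees with $n$ and $n'=n^{C_0}$ edges. In $T'$, multiply labels and graph distances by $\varpi=L_n/L_{n'}$, heights by $\varpi^2$, and sizes by $\varpi^4$. By Lemma 2, we can couple the trees so that their contours and labels differ by at most $b=n^\alpha$ with high probability. A time $s$ designates the two vertices $u(s),u'(s)$ of these initial trees, and it keeps doing so when the trees are modified.

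### 6.1 Narrow necks

Let $P$ be a labeled tree with between $m$ and $2m$ edges. Measure distances in units of $L_m$. The *altitude* $\mathrm{alt}(v)$ is the distance to $o$ in $Q(P)$. Fix powers $h\ll h_1\ll h_2\ll h_3$ of $h$.

The *neck* of $P$ is the embedded ball of radius $h_2/2$ around $o$, together with the root edge if it lies there. If $P$ has depth at most $h$, the neck determines the two sides of the slice. So replacing $P$, inside a larger tree, by a tree with the same neck only replaces the part of the map beyond the neck.

Call a vertex $u$ *clean* in $P$ if:

- all vertices of altitude at least $h_2/4$ have a geodesic to $o$ through a common vertex $g$ of altitude $h_1$;
- all vertices of altitude at least $h_3$ have one through a common vertex $g^*$ of altitude $6h_2$;
- $\mathrm{alt}(u)\ge h_3$, and $(o,u)$ is $(h_1/10,20h)$-regular.

We choose $g$ as a function of the neck, and let $g^-$ be the midpoint of a fixed geodesic from $g$ to $o$. By Lemmas 5 and 7, for some $\chi\in(0,1)$ and all large $m$, a uniform vertex of a uniform tree is clean with probability at least $1-h^\chi$.

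**Lemma 14.** *Let $P$ be a subtree of depth at most $h$ in a tree $\bar T$, and consider distances in $Q(\bar T)$.*

1. *Geodesics between vertices outside $P$ visit $P$ only at altitude at most $3h$. Their lengths depend on $P$ only through its neck.*
2. *Let $u$ be clean, and let $v$ be outside $P$ or of altitude at most $4h$. Then a geodesic from $u$ to $v$ descends at unit speed through $g$ and $g^-$. So $d(u,v)-\mathrm{alt}(u)$ is the same for all clean $u$, and depends on $P$ only through its neck.*
3. *Two clean vertices have the same distance in $Q(P)$ and $Q(\bar T)$.*

**Proof.** The sides of the slice have length about $h$ and meet at $o$. This gives point 1.

For point 2, let $w$ be the first vertex of altitude $10h$ on a geodesic from $u$ to $v$. This geodesic later reaches altitude $4h$, after length at most $\mathrm{alt}(u)+4h$. So it reaches $w$ after length at most $\mathrm{alt}(u)-2h$.

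In $Q(P)$, regularity gives a geodesic from $w$ to $u$ through a pinch of altitude less than $h_1/3$, hence one through $g^-$ and $g$. It is too short to approach the cut, so it is also a path in $Q(\bar T)$. This proves point 2.

For point 3, the path through $g^*$ is shorter than any path that reaches the cut. □

### 6.2 Pockets

Let $J=h^{-4-\chi/2}$. For each $j$ with $\kappa\le j/J<1$, put $m_j=n^{j/J}$, and take a grid of heights with spacing $\sqrt{m_j}$ and a uniform shift. We use the same grids in both trees.

A *candidate* of level $j$ is a subtree rooted on this grid with size in $[m_j,2m_j]$. It is a *pocket* if its depth is at most $hL_{m_j}$. Pockets with $m_j\le n^{2\kappa}$ are *seeds*.

Given their sizes and the rest of the tree, the subtrees rooted at a given height are independent and uniform. The expected total size of the candidates of one level is $O(n)$. By standard tail bounds, we may assume that each tree we meet, of size $k$, has height at most $k^{1/2}n^\alpha$ and label range at most $k^{1/4}n^\alpha$. Hence a chain of nested pockets has length $O(Jn^\alpha)$.

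Two pockets of level $j$, in $T$ and $T'$, are *partners* if they are rooted at the same height, their contour intervals differ by at most $m_j^{3/4}$ steps, and each attains its minimal label in the common part. A time is *admissible* if:

- the pockets that contain it in $T$ and $T'$ are partners;
- the exponents $j/J$ of these pockets meet every subinterval of $[\kappa,1]$ of length $\beta/2$.

**Lemma 15.** *For small $h$, a uniform time is admissible with probability at least $1-\eta-o(1)$. Moreover, the expected number of pairs formed by a pocket and one of its non-clean vertices is at most $(\eta+o(1))n$.*

**Proof.** Let $I(x)$ be the excursion interval of the contour of $T$ above height $x$ that contains the given time. Its analog in $T'$ lies between $I(x+2b)$ and $I(x-2b)$. By monotonicity, among heights with $|I(x+2b)|=O(m_j)$, only $O(bm_j^{1/4})$ satisfy $|I(x-2b)|-|I(x+2b)|>m_j^{3/4}$. The grid avoids these heights with high probability.

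With high probability too, a candidate has size and depth away from the thresholds, and has its minimal label away from the ends of its interval. This gives the first condition.

Given the pointed map, the root of a uniform tree is a uniform corner. So a candidate is a pocket with conditional probability equal to the proportion of its corners with altitude at most about $h$. By (B2) and Proposition 3, for small $h$ this proportion lies between $h^{4+\chi/8}$ and $h^{4-\chi/8}$, outside probability $h^{10}$. The count of non-clean vertices is therefore at most $CJh^{4+7\chi/8}n$, which gives the last statement.

Away from its ends, the contour has bounded density with respect to simple random walk. For the walk, membership of a time in a pocket of level $j$ depends only on the $O(m_j)$ surrounding steps, their label increments, and the height modulo $\sqrt{m_j}$. That height equidistributes in $O(m_j)$ steps.

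Counted with multiplicity, the candidates occupy a fraction of time bounded below. Those of height at most $\sqrt{m_j}\log(1/h)$ have multiplicity $O(\log(1/h))$, and the others contribute $O(h^{10})$. By a second moment bound, pockets of level $j$ occupy a fraction at least $h^{4+\chi/4}$ of all but a proportion $o(1)$ of the intervals of length $m_jn^{1/(2J)}$.

Pockets of higher levels are much longer than these intervals. So a time misses $k$ given levels with probability at most $(1-h^{4+\chi/4})^k+o(1)$. Take $k=\beta J/5$ and sum over $O(1/\beta)$ windows. □

### 6.3 Modifying one tree

Fix universal exponents such that
$$m^{-1/25}\ll m^{-c_0}\ll m^{-c_1}\ll m^{-c_2}\ll m^{-c_3}\ll m^{-c_4}.$$
Put $N=n^{2\beta}$, and fix powers of $N$ with
$$1/N\gg r\gg\zeta_0,\qquad M=r^{-3},\qquad \zeta_0\gg\rho_1\gg\rho_2\gg\zeta.$$
We take $\beta$ so small that $m^{-c_4}\ll\zeta$ for all $m\ge n^{2\kappa}$.

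We process the pockets other than seeds by decreasing height of their roots, so inner pockets come first. For a pocket $P$ of level $j$, put $m=m_j$ and use the unit $L_m$. Mark $o$ and $N$ uniform vertices of $Q(P)$. Then perform $M$ moves, each with independent uniform choices of:

- a pair of marks;
- a position in $[0,N]$;
- an amplitude $\xi\in[-m^{-c_2},m^{-c_2}]$, rounded to a whole number of edges;
- a threshold in $[h_2,2h_2]$.

A move is carried out only if the altitude of its center exceeds the threshold.

Apply Proposition 11 with $\rho=m^{-c_3}$. Outside probability $O(\rho/h_2)$, the threshold test gives the same answer before and after a move. So the final law is within $O(M\rho/h_2)$ of uniform, and the neck is unchanged outside an event of the same order. If the neck has changed, we revert to the input.

We then make the law exactly uniform, by a maximal coupling conditional on the neck, and graft the resulting labeled tree in place of $P$. We keep the vertex set, and the names of the vertices in the neck. We say that $P$ *fails* if one of these two corrections is needed, or if a move violates point 2 of Proposition 11.

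This operation preserves the uniform law of the whole tree. It also preserves all labels outside $P$, and the sizes and depths of the pockets still to be processed. Lastly, we process the whole tree in the same way, with $m=n$ and without threshold or neck.

**Lemma 16.** *With probability $1-o(1)$, for a given candidate $P$ with $m>n^{2\kappa}$ or for the whole tree, all distances in $Q(P)$ stay within $m^{-c_4}$ of their initial values until its own moves are completed.*

**Proof.** By Lemma 14, an inner pocket affects a distance only if it contains an endpoint. There are $O(Jn^\alpha)$ such pockets. One of size at most $m^{1-5c_4}$ changes the distance by at most a constant times its diameter, which is $O(m^{-5c_4/4}n^\alpha)$.

There are at most $m^{6c_4}$ larger inner pockets. With high probability none of them fails, and then each changes distances by at most $Mm^{-c_3/2}$. The same bound holds for $P$ itself. □

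### 6.4 Coupling the modifications

We apply this procedure to both trees, and couple the choices made in partners. Each tree keeps the law just described. For each pair of partners $P,P'$, we construct a set $G(P)$ of admissible times that are clean in both, before and after processing. After processing, it will satisfy, for $s,t\in G(P)$,
$$|\ell(u(s))-\ell'(u'(s))|\le kn^\kappa,\qquad |d_{\rm gr}(s,t)-d'_{\rm gr}(s,t)|\le3kn^\kappa.\tag5$$
Here distances are those of $Q(P)$ and $Q(P')$, and $k$ is the maximal length of a chain of nested pockets inside $P$, counting $P$.

For seeds we keep all admissible clean times. Then (5) holds because the diameters are less than $n^\kappa$.

Now let $P,P'$ be larger partners, or the whole trees, for which cleanliness is not required. Let $G^-$ be the set of admissible times of $P$ that belong to $G(P_1)$ for their maximal inner pocket $P_1$, and are clean in $P$ and $P'$ before processing. These inner pockets have size at least $mn^{-\beta}$, so they divide $G^-$ into at most $2n^\beta$ *classes*.

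The steps below use events of probability $1-o(1)$. If one of them fails, we set $G(P)=\emptyset$.

**Step 1: the error between classes.** Use the same $N$ uniform times as marks in both maps, which is possible with high probability. In each class, choose a mark $x_i$ as representative. Discard the classes that have none. Their expected relative mass is $O(n^\beta/N)$. Let $X$ consist of the representatives and $o$.

The coding functions of the initial subtrees are $m^{-1/25}$-close. By Propositions 3 and 13, the *initial* errors on $X$ have the form (4), with $|c_e|\le m^{-c_1}$.

For $u,v$ in different classes $i,j$, Lemma 14 shows that $d_{\rm gr}(u,v)-\ell(u)-\ell(v)$ equals its value at $(x_i,x_j)$. By the same lemma, no earlier modification has changed the latter value. Hence the current error at $(u,v)$ is the initial error at $(x_i,x_j)$, up to $2(k-1)n^\kappa+O(b)$ edges. Within a class, (5) holds with $k-1$, by point 3 of Lemma 14. The initial error at $(x_i,o)$ is $O(b)$ edges.

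Let $a_e(u,v)=1$ if $e$ lies on the initial geodesic between the representatives of $u$ and $v$, and $a_e(u,v)=0$ otherwise. Here $o$ represents itself. It remains to subtract $\sum_ec_ea_e(u,v)$ from the errors on most of $G^-\cup\{o\}$.

**Step 2: where to act.** By Lemmas 7 and 16, the vertex at a given position on the geodesic between two marks is the same in all versions of the two maps, up to a distance $\ll\zeta$. We neglect such errors.

We claim that each $e$ has a *zone*, meaning an interval of length $r^2$ of positions on a geodesic between marks, with these properties. Its points $z$ have altitude at least $3h_2$ (this is not required for the whole trees). For all $u,v\in G^-\cup\{o\}$, the excess $\mathrm{ex}_{uv}(z)$ is negligible if $a_e(u,v)=1$, and at least $\zeta_0/2$ otherwise.

Let $e\subset\gamma_{ij}$. By Lemma 9, each pair of $X$ that does not use $e$ has excess at least $\zeta_0$ on $e$, except on an interval of length $O(r^3)$. Let $g_i,g_i^-$ be the vertices of Section 6.1 for the pocket of class $i$. Choose an interval of length $r^2$ in $e$ that avoids these exceptions, and stays at distance $r^2$ from $g_i,g_i^-,g_j,g_j^-$.

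If this interval lies between $x_i$ and $g_i^-$, Lemma 14 shows that $e$ is used exactly by the pairs containing $i$. The same pairs use the positions between $g_i$ and $g_i^-$, so we move the interval to the middle of that segment. We do likewise for $j$.

The interval now lies between $g_i$ and $g_j$ (or $o$). For each class $l$, Lemma 14 gives a geodesic from every vertex of that class to $z$ that descends through $g_l$. So the excess of a pair in different classes is that of their representatives. The excess of a pair in class $l$ is at least $2d(g_l,z)\ge r^2$.

Finally, suppose that the interval contains a point of altitude at most $5h_2$ in $P$. By cleanliness in $P$, $a_e$ is then the indicator of the pairs containing $o$. In that case we use instead positions with altitude in $[4h_2,5h_2]$ on a geodesic from a representative to $o$. This proves the claim.

**Step 3: the moves.** Use the same pairs, positions and thresholds in both maps. With high probability, the same moves are carried out. A move falls in a given zone with probability at least $cr^2/N^3$. So with high probability we can assign to each $e$ a distinct move in its zone.

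For that move, let $\xi'=\xi+c_e/2$, modulo the length of $[-m^{-c_2},m^{-c_2}]$. For all other moves, let $\xi'=\xi$. Given the input maps and all the other parameters, the $\xi'$ are again independent and uniform, so this is a valid coupling. As $|c_e|\le m^{-c_1}$, with high probability no amplitude wraps around.

Let $z_l$ be the center of the $l$-th move carried out, and let $A_l(u,v)$ be the indicator that $\mathrm{ex}_{uv}(z_l)\le\zeta/2$. We claim that, after discarding a proportion $o(1)$ of the times, all remaining pairs, including those containing $o$, satisfy
$$\hat d(u,v)-d(u,v)=2\sum_l\xi_lA_l(u,v)+O(M/L_m),\tag6$$
and that the same formula holds in $Q(P')$ with $\xi'_l$ and the same $A_l$.

First discard the times within $\rho_1$ of $o$ or of a center. By (B2) and Proposition 3, their proportion is $O(M\rho_1^3)$.

Next apply Lemma 10, with parameters $\rho_1/10$ and $2\rho_2$, to both maps before and after the moves. Discard the times outside the four resulting sets.

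Finally, cut time into intervals of length $\rho_2^5$ and sample $\rho_2^{-6}$ auxiliary times. Discard the remaining times of every interval in which no auxiliary time remains. Their expected proportion is $O(\rho_2)$.

Proposition 11 and a union bound give (6) for all pairs among the auxiliary times and $o$. Now let $u,v$ be any remaining pair. If $d(u,v)\le\rho_1/2$, then their geodesics avoid all the surgeries and every $A_l(u,v)$ vanishes, so (6) holds.

Otherwise, let $x$ be a remaining auxiliary time in the interval of $u$. The difference $d(u,\cdot)-d(x,\cdot)$ is constant outside $B(u,\rho_1/10)$, both before and after the moves. Evaluating it at distance $\rho_1/5$ from $u$ shows that the two constants are equal. So replacing $u$ by $x$ changes neither side of (6). Doing the same for $v$ proves (6).

By Step 2, the move assigned to $e$ has $A_l=a_e$. Hence
$$\hat d-\hat d'=d-d'-\sum_ec_ea_e+O(M/L_m)$$
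on all remaining pairs. Let $G(P)$ be the set of remaining times that are also clean after processing. Since $C(b+M)\le n^\kappa$, Step 1 gives (5). For the labels, apply the last display to the pairs $(u,o)$.

### 6.5 End of the proof

Let $G$ be the set obtained for the whole trees. A time is missing from $G$ for one of three reasons.

- It is not admissible.
- It is not clean in some pocket, in one of the two trees, before or after processing. Each of these versions of a candidate is uniform given its size, so Lemma 15 applies to each.
- It lies in a pocket where an event of probability $1-o(1)$ failed, or in a discarded part of relative mass $o(1)$.

The first two reasons account for expected measure $O(\eta)+o(1)$. The third accounts for $o(1)$, because $J$ is fixed and the candidates of each level have expected total size $O(n)$.

On $G$, the graph distances of the two final quadrangulations differ by at most $CJn^{\alpha+\kappa}\le n^{2\kappa}$. On all vertices they differ by at most $n^{1/4-c}$, with $c$ universal, by Proposition 3 and Lemma 16. Both quadrangulations are exactly uniform.

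If $C_0$ is large, Proposition 3 couples the second quadrangulation with $S$ so that distances agree within $1/L_n$ after rescaling. The correspondence it provides couples the uniform measure with $\lambda$. Composing the correspondences and the couplings gives $\mathcal R_n$, $\mathcal G_n$ and $\nu_n$, after adjusting $O(1/n)$ of the mass. This proves Theorem 1. □

## 7 Concluding remarks

**The exceptional set.** We expect that the whole spaces can be coupled with distortion $n^{o(1)}$, but our method does not show this. It discards the necks of the pockets, the neighborhoods of the surgeries, and the pockets in which a coupling of amplitudes fails. On these sets we only obtain the bound of point 3.

**The size of the error.** We do not know the true order of the error on $\mathcal G_n$. A power of $\log n$, as in the strong approximation of random walks [10], is a natural guess. In our proof the main loss is the rounding term in (6), which is proportional to the number of moves.
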